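\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}

\title{The Entropy of Mixtures under Strict Contractions:\\ Kneser--Poulsen Inequalities in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One expects the entropy of a mixture to decrease when its components are moved closer together. For spherically symmetric unimodal components this is an open problem, and its case of R\'enyi order zero is the Kneser--Poulsen conjecture on the volume of a union of balls. This article proves these inequalities, with no error term and in every dimension, for all contractions whose Lipschitz constant is at most an absolute constant. For congruent balls the constant $1/2$ suffices. For unions and intersections of balls of arbitrary radii the constant $1/100$ suffices, and it also serves for the differential entropy of any mixture of spherically symmetric unimodal densities. A constant tending to $1$ with the dimension suffices for intersections of congruent balls, and for unions of subexponentially many congruent balls. Applications to hypothesis testing and channel capacity are given.
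\end{abstract}

\section{Introduction}

Mixture densities $f=\sum_i p_i\varphi_i(\cdot-x_i)$ describe the output of a noisy channel with a discrete input, the data in a classification problem, and the state of a physical memory. Their differential entropy $h(f)=-\int f\log f$ can rarely be computed, so one wants to understand it through the geometry of the centers $x_i$. Melbourne, Talukdar, Bhaban, Madiman and Salapaka \cite{MTBMS} studied the two extremes of the concavity deficit $h(f)-\sum_i p_ih(\varphi_i)$. They showed that it is small when the components are close in total variation, and that it is close to $H(p)$ when spherically symmetric log-concave components are well separated. Behind both results lies a basic question: does bringing the centers closer always reduce the entropy?

Write $h_\alpha(f)=\frac1{1-\alpha}\log\int f^\alpha$ for the R\'enyi entropy, with $h_1=h$, $h_0(f)=\log|\{f>0\}|$ and $h_\infty(f)=-\log\|f\|_\infty$. Aishwarya, Alam, Li, Myroshnychenko and Zatarain-Vera \cite{AALMZ} asked when $h_\alpha(T(X)+W)\le h_\alpha(X+W)$ holds for a $1$-Lipschitz map $T$ and a symmetric log-concave noise $W$. For $\alpha=0$ and $W$ uniform on a ball, this is the conjecture made by Poulsen \cite{Pou} and Kneser \cite{Kne55} in 1954--55, which is open in every dimension $d\ge3$.

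Our first result answers the question up to an absolute constant in the Lipschitz condition. Let $U$ be uniform on the unit ball of $\R^d$. By the layer cake formula, a random vector has a density $\psi(|z|)$ with $\psi$ non-increasing exactly when it has the law of $RU$ for some $R>0$ independent of $U$. This class contains every spherically symmetric log-concave density. We allow $R$ to depend on the input, so the components of the mixture may have different shapes.

\begin{thm}\label{thm:entropy}
Let $(X,R)$ take values in $\R^d\times(0,\infty)$ and be independent of $U$, and put $W=RU$. If $T:\R^d\to\R^d$ is $\frac1{100}$-Lipschitz, then
\begin{equation*}
h(T(X)+W)\le h(X+W)
\end{equation*}
whenever both sides are defined. The same inequality holds for $h_\alpha$ when $\alpha\in[0,2]\cup\{3,4,\dots\}\cup\{\infty\}$.
\end{thm}

Theorem \ref{thm:entropy} is deduced from a geometric statement. Let $B(x,r)$ denote the open Euclidean ball. For configurations $x=(x_1,\dots,x_N)$ and $y=(y_1,\dots,y_N)$ in $\R^d$, call $y$ a \emph{$\lambda$-contraction} of $x$ if $|y_i-y_j|\le\lambda|x_i-x_j|$ for all $i,j$.

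\begin{thm}\label{thm:balls}
If $y$ is a $\frac1{100}$-contraction of $x$, then for all radii $r_1,\dots,r_N>0$,
\begin{align}
\Big|\bigcup_i B(y_i,r_i)\Big|&\le\Big|\bigcup_i B(x_i,r_i)\Big|,\label{eq:union}\\
\Big|\bigcap_i B(y_i,r_i)\Big|&\ge\Big|\bigcap_i B(x_i,r_i)\Big|.\label{eq:inter}
\end{align}
\end{thm}

The Kneser--Poulsen conjecture, and its companion for intersections \cite{Gro,KW}, assert \eqref{eq:union} and \eqref{eq:inter} for $1$-contractions. For congruent balls, which is the original setting, we obtain much better constants. Binomial coefficients are defined through the Gamma function, and $C$ denotes a sufficiently large absolute constant.

\begin{thm}\label{thm:congruent}
Let $d,N\ge2$, let $r_1=\dots=r_N$, and let $y$ be a $\lambda$-contraction of $x$.
\begin{enumerate}
\item[(a)] Both \eqref{eq:union} and \eqref{eq:inter} hold if $\lambda\le\lambda_d:=\big(\frac12\binom d{d/2}\big)^{-1/d}$. In particular they hold if $\lambda\le\frac12$.
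\item[(b)] Both hold if $\lambda\le1-C(d^{-1}\log N)^{1/4}$.
\item[(c)] Inequality \eqref{eq:inter} holds, for every $N$, if $\lambda\le1-C(d^{-1}\log d)^{1/2}$.
\end{enumerate}
Moreover, let $f$ and $g$ be mixtures, with the same weights, of the uniform densities on the balls about the $x_i$ and the $y_i$ respectively. In cases (a) and (b), $\int\Psi(f)\le\int\Psi(g)$ for every convex $\Psi$ with $\Psi(0)=0$. Hence $h_\alpha(g)\le h_\alpha(f)$ for all $\alpha\in[0,\infty]$.
\end{thm}

For example, $\lambda_2=1$, $\lambda_3=(3\pi/16)^{1/3}\approx0.838$ and $\lambda_4=3^{-1/4}\approx0.760$. Part (a) says that doubling the original configuration compensates for any contraction whatsoever. These results are not perturbative, since nothing is assumed about the size of the configuration relative to the radii. We do not settle the case $\lambda=1$ for $d\ge3$.

The inequalities \eqref{eq:union} and \eqref{eq:inter} have a long history. Kneser \cite{Kne55} proved \eqref{eq:union} for congruent balls up to a factor $3^d$. Csik\'os \cite{Cs98,Cs01} treated contractions that can be realized by a monotone continuous motion, and Bezdek and Connelly \cite{BC} settled the plane. In dimension $d$, the admissible number of balls has been raised from $d+1$ \cite{Gro,CP} to $d+3$ \cite{BC}, $d+4$ \cite{WP} and $d+5$ \cite{ABPR}. Other results concern uniform or coordinatewise contractions \cite{BN,ABPR} and configurations with few overlaps \cite{Gor}. On the entropic side, \cite{AALMZ} treats special inputs and maps, the order $2$, and the orders $2,\dots,d+3$ for noise uniform on a ball. Aishwarya and Li settled the case of Gaussian noise \cite{AL}, and related Gaussian convolution to the conjecture with variable radii \cite{AL2}. We know of no earlier result that gives \eqref{eq:union} or \eqref{eq:inter} for all $\lambda$-contractions, for any fixed $\lambda>0$ and any $d\ge3$.

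Our proofs begin with the known fact \cite{Ale,BC} that a contraction becomes a monotone motion in $\R^{2d}$. Slicing the lifted balls gives only an inequality averaged over the radius. We remove the average by a concavity property, at the price of a dilation of the centers. For unequal radii this lift fails, because it gives a ball of radius $r$ the weight $r^{2d}$ in place of $r^d$. We replace it with a volume-preserving deformation of ellipsoids, sheared along the graph of the contraction, which passes through the scales of the radii from the largest to the smallest.

The article is organized as follows. Section \ref{sec:prelim} proves a monotonicity principle for volume-preserving flows, and the averaging lemma. Section \ref{sec:congruent} proves Theorem \ref{thm:congruent}, and Section \ref{sec:radii} proves Theorem \ref{thm:balls}. Section \ref{sec:app} derives Theorem \ref{thm:entropy} and further applications.

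\section{Notation and Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for both the Euclidean norm and Lebesgue measure, and $\omega_d$ for the volume of the unit ball. The duplication formula gives $\binom d{d/2}\le2^d$. By Kirszbraun's theorem \cite{Kir}, a $\lambda$-contraction has the form $y_i=T(x_i)$ for a $\lambda$-Lipschitz map $T:\R^d\to\R^d$.

Throughout, $F$ is a real function on subsets of $\{1,\dots,N\}$ that satisfies $F(\emptyset)=0$ and is submodular:
\[
F(A\cup A')+F(A\cap A')\le F(A)+F(A').
\]
For $r=(r_1,\dots,r_N)$ define
\[
\V(x,r)=\int_{\R^d}F\big(\{i:z\in B(x_i,r_i)\}\big)\,dz .
\]
This function is continuous, and $\V(tx,tr)=t^d\V(x,r)$. Three choices of $F$ will be used. The choice $F(A)=\mathbf 1\{A\ne\emptyset\}$ gives the volume of the union. The choice $F(A)=-\mathbf 1\{\#A=N\}$ gives minus the volume of the intersection. For unit radii and convex $\Psi$, the choice $F(A)=-\Psi(\sum_{i\in A}p_i/\omega_d)$ gives $-\int\Psi(f)$. In each case the goal is $\V(y,r)\le\V(x,r)$.

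The following lemma extends the monotonicity theorems of Csik\'os \cite{Cs98,Cs01} to sets that change their shape. For moving balls, the monotonicity in the level $\ell$ is the key observation of Bezdek and Connelly \cite{BC}. Velocity fields were used for Gaussian mixtures in \cite{AL}.

\begin{lem}\label{lem:flow}
Let $u_1,\dots,u_N$ be $C^1$ functions on $[t_0,t_1]\times\R^m$ whose sublevel sets $\{u_i\le\ell_0\}$ are bounded. Let $v_1,\dots,v_N$ be continuous time-dependent vector fields, $C^1$ in space, with
\[
\operatorname{div}v_i=0,\qquad \partial_tu_i+\langle v_i,\nabla u_i\rangle=0 .
\]
Suppose that
\[
Q_{ij}:=\langle v_i-v_j,\nabla u_i-\nabla u_j\rangle\le0\quad\text{wherever } u_i\le\ell_0\text{ and }u_j\le\ell_0 .
\]
Put $M(t,\ell)=\int F(\{i:u_i(t,\zeta)<\ell\})\,d\zeta$. Then $M(t_1,\ell)-M(t_0,\ell)$ is non-negative and non-decreasing in $\ell\le\ell_0$.
\end{lem}

\begin{proof}
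Let $\chi$ be smooth and non-increasing, equal to $1$ on $(-\infty,-\eta]$ and to $0$ on $[0,\infty)$. With $\mathbf e=(1,\dots,1)$, define on $\R^N$
\[
\Phi(\xi)=\sum_AF(A)\prod_{i\in A}\chi(\xi_i)\prod_{i\notin A}(1-\chi(\xi_i)),\qquad
K(\xi)=\int_0^\infty\Phi(\xi+s\mathbf e)\,ds .
\]
Subscripts on $\Phi$ and $K$ denote partial derivatives. Since $\Phi$ vanishes on $[0,\infty)^N$, the function $K$ is smooth and $\sum_jK_j=-\Phi$. Both $\Phi_i$ and $K_i$ vanish where $\xi_i\ge0$. For $i\ne j$, the derivative $\Phi_{ij}$ is $\chi'(\xi_i)\chi'(\xi_j)$ times an average of second differences of $F$, so $\Phi_{ij}\le0$.

Evaluate these functions at $u-\ell\mathbf e$, where $u=(u_1,\dots,u_N)$. Then $K_i$ has compact support in space. As $v_i$ is divergence free,
\[
0=\int\langle v_i,\nabla K_i\rangle=\sum_j\int K_{ij}\langle v_i,\nabla u_j\rangle .
\]
Consequently
\begin{align*}
\frac d{dt}\int\Phi
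&=-\sum_i\int\Phi_i\langle v_i,\nabla u_i\rangle
=\sum_{i,j}\int K_{ij}\langle v_i,\nabla u_i\rangle\\
&=\sum_{i,j}\int K_{ij}\langle v_i,\nabla u_i-\nabla u_j\rangle
=\sum_{i<j}\int K_{ij}Q_{ij}.
\end{align*}
For $i\neq j$, the factor $K_{ij}(u-\ell\mathbf e)=\int_{-\infty}^\ell\Phi_{ij}(u-s\mathbf e)\,ds$ is non-positive and non-increasing in $\ell$. It vanishes unless $u_i,u_j<\ell$. So the time derivative is non-negative and non-decreasing in $\ell\le\ell_0$. Integrate over $t$ and let $\eta\to0$, using dominated convergence.
\end{proof}

The next lemma exchanges an average over radii for a dilation of the centers. For unions of congruent balls, the concavity in its proof is a classical property of parallel volumes \cite{Kne51,Sta}.

\begin{lem}\label{lem:avg}
The function $t\mapsto\V(tx,r)$ is non-decreasing on $(0,\infty)$. Let $\rho$ be a random variable in $(0,1]$ and put $b=\E\rho^d$. Then
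\begin{equation}\label{eq:lower}
b\,\V(x,r)\le\E\,\V(x,\rho r).
\end{equation}
If $|r_i-r_j|\le\frac12|x_i-x_j|$ for all $i,j$, then also
\begin{equation}\label{eq:upper}
\E\,\V(x,\rho r)\le b\,\V(b^{-1/d}x,r).
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:flow} at level $0$ to $u_i=|z-tx_i|^2-r_i^2$ and $v_i=x_i$. Here $Q_{ij}=-2t|x_i-x_j|^2$, which gives the first claim. Hence $\V(x,\rho r)=\rho^d\V(x/\rho,r)\ge\rho^d\V(x,r)$, and \eqref{eq:lower} follows.

For \eqref{eq:upper}, take $t\ge1$, $\ell_0=1$, $v_i=x_i$ and $u_i=|a_i|^2$, where $a_i=(z-tx_i)/r_i$. Then
\[
\tfrac12r_ir_j(\nabla u_i-\nabla u_j)=r_ja_i-r_ia_j=t(x_j-x_i)+(r_j-r_i)(a_i+a_j).
\]
By the hypothesis on the radii, $Q_{ij}\le0$ when $|a_i|,|a_j|\le1$.

Put $J(s)=\V(x,s^{1/d}r)$. In the variables $p=t^d$ and $q=\ell^{d/2}$ we have $M(t,\ell)=pJ(q/p)$. Lemma \ref{lem:flow} shows that, in the sense of distributions on $\{p>1,\ 0<q<1\}$,
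\[
0\le\partial_p\partial_q\big(pJ(q/p)\big)=-qp^{-2}J''(q/p).
\]
So the continuous function $J$ is concave on $(0,1]$. Jensen's inequality gives $\E J(\rho^d)\le J(b)=b\,\V(b^{-1/d}x,r)$.
\end{proof}

\section{Congruent balls}\label{sec:congruent}

In this section all radii are equal, and the second argument of $\V$ is their common value. By scaling it suffices to treat unit balls. We write $\V(x)=\V(x,1)$.

\begin{prop}\label{prop:lift}
Let $2\le k\le d$. Suppose that $y$ is a $1$-contraction of $x$, and that one of the two configurations lies in a $k$-dimensional subspace. Then
\[
\V(y)\le\V(\Lambda_kx),\qquad\text{where}\quad
\Lambda_k^d=\frac{\Gamma((d+k)/2)}{\Gamma(d/2+1)\,\Gamma(k/2)} .
\]
\end{prop}

\begin{proof}
Following \cite{Ale,BC}, let $\zeta_i(t)=(y_i\cos t,\,x_i\sin t)$ for $0\le t\le\pi/2$. This motion takes place in a space of dimension $d+k$, and its pairwise distances are non-decreasing. Apply Lemma \ref{lem:flow} to $u_i=|\zeta-\zeta_i(t)|^2$ and $v_i=\zeta_i'(t)$, for which $Q_{ij}=-\frac d{dt}|\zeta_i-\zeta_j|^2\le0$ everywhere. The endpoints are congruent to $(y,0)$ and $(x,0)$ in $\R^d\times\R^k$. Slicing parallel to $\R^d$ shows that
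\begin{equation}\label{eq:slice}
\ell\mapsto\int_0^\ell\big(\V(x,\sqrt s)-\V(y,\sqrt s)\big)(\ell-s)^{k/2-1}\,ds
\end{equation}
is non-negative and non-decreasing on $(0,\infty)$.

Differentiating at $\ell=1$ gives $\E\,\V(y,\rho)\le\E\,\V(x,\rho)$. Here $\rho=1$ if $k=2$, and otherwise $\rho^2$ has density $(k/2-1)(1-s)^{k/2-2}$ on $(0,1)$. In both cases $\E\rho^d=\Lambda_k^{-d}$. Apply \eqref{eq:lower} to the left side and \eqref{eq:upper} to the right side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:congruent}, (a) and (b)]
We show that $\V(y)\le\V(x)$ for every $F$, which also gives the statement about $\Psi$. For (a), note that $\Lambda_d=1/\lambda_d<2$ and that $y$ is a $1$-contraction of $\lambda_dx$. So Proposition \ref{prop:lift} applies with $k=d$.

For (b) we use the Johnson--Lindenstrauss lemma \cite{JL}. It provides an absolute constant $C_0\ge4$ such that, for $0<\eta<1$ and $k=\lceil C_0\eta^{-2}\log N\rceil$, there are points $z_i\in\R^k$ with
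\[
|y_i-y_j|\le|z_i-z_j|\le(1+\eta)|y_i-y_j| .
\]
Put $\theta=d^{-1}\log N$ and $\eta=\theta^{1/3}$. We may assume that $\theta$ is small, since otherwise (b) is vacuous. Then $s:=k/d\le2C_0\theta^{1/3}\le\frac12$. Two applications of Proposition \ref{prop:lift} give
\[
\V(y)\le\V(\Lambda_kz)\le\V\big(\Lambda_k^2(1+\eta)\lambda x\big).
\]
With $\rho$ as in the proof of that proposition,
\[
\Lambda_k^{-d}=\E\rho^d\ge(1-s)^{d/2}\,\mathbb P(\rho^2\ge1-s)\ge(1-s)^{d/2}s^{k/2}.
\]
Therefore $\log(\Lambda_k^2(1+\eta))\le2s+s\log(1/s)+\eta\le C\theta^{1/4}$. Thus $\Lambda_k^2(1+\eta)\lambda\le1$, and monotonicity under dilation completes the proof.
\end{proof}

For part (c), define $q_x(\tau)=|\bigcap_iB(\tau x_i,1)|/\omega_d$ for $\tau\ge0$. By the Brunn--Minkowski inequality, $q_x$ is log-concave. Since $q_x\le q_x(0)=1$, it is also non-increasing.

\begin{lem}\label{lem:q}
If $q_x(1)=e^{-D}>0$, then $e^Dq_x(\tau)\ge1+D(1-\tau)$ for $\tau\le1$, and $e^Dq_x(\tau)\ge1-9D\tau^2$ for $\tau\ge1$.
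\end{lem}

\begin{proof}
For $\tau\le1$, log-concavity gives $q_x(\tau)\ge e^{-D\tau}$, which implies the first bound.

For the second, translate so that $x_1=0$. Put $\delta=\max_i|x_i|$ and $H(\theta)=\max_i\langle-x_i,\theta\rangle\ge0$, with $\theta$ uniform on the unit sphere. Two unit balls with centers at distance $\delta$ intersect inside a ball of radius $\sqrt{1-\delta^2/4}$, so $d\delta^2\le8D$.

The function $j(t)=1-(1-t)_+^d$ is concave and non-decreasing on $[0,\infty)$, with $j(0)=0$ and $j(t)\le dt$. If $t\theta\in\bigcap_iB(x_i,1)$, then $t<1-H(\theta)$. Polar coordinates therefore give $\E j(H)\le1-e^{-D}\le D$. Conversely, if $0\le t<1-\tau H(\theta)-\tau^2\delta^2$, then for every $i$,
\[
|t\theta-\tau x_i|^2\le(t+\tau H(\theta))^2+\tau^2\delta^2<1 .
\]
Hence, for $\tau\ge1$,
\[
1-q_x(\tau)\le\E j(\tau H+\tau^2\delta^2)\le\tau\E j(H)+d\tau^2\delta^2\le9D\tau^2. \qedhere
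\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:congruent}, (c)]
Put $k=d/2+1$ and $\eta=\sqrt{k^{-1}\log k}$. It suffices to treat $\lambda=e^{-5\eta}$ for all large $d$. Let $G$ have the Gamma distribution with shape $k$ and scale $1$. Apply \eqref{eq:slice} to the intersection, with $d$ extra dimensions and the configurations $y$ and $\lambda x$. Taking the Laplace transform in $\ell$ gives
\begin{equation}\label{eq:laplace}
\E\,q_x\big(\lambda\sqrt{\beta/G}\big)\le\E\,q_y\big(\sqrt{\beta/G}\big)\qquad\text{for all }\beta>0 .
\end{equation}

Suppose that $q_y(1)<q_x(1)=e^{-D}$. Kirszbraun's theorem shows that $q_y>0$ near $1$. Let $2\mu\ge0$ be a subgradient of $-\log q_y$ at $1$. Since $\tau-1\ge\log\tau$, we have $q_y(\tau)\le q_y(1)\tau^{-2\mu}$. Then \eqref{eq:laplace} yields
\begin{equation}\label{eq:contra}
e^D\,\E\,q_x\big(\lambda\sqrt{\beta/G}\big)<\frac{\Gamma(k+\mu)}{\Gamma(k)\,\beta^\mu}\qquad\text{for all }\beta>0 .
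\end{equation}
We contradict this in two cases.

Suppose first that $\mu\ge k\eta$, and take $\beta=(k+\mu)/\lambda^2$. The left side of \eqref{eq:contra} is at least
\[
\mathbb P(G\ge k+\mu)\ge(k+\mu)^{k-1}e^{-k-\mu}/\Gamma(k).
\]
Stirling's bound $\Gamma(s)\le3s^{s-1/2}e^{-s}$ for $s\ge1$ then gives $1<3\lambda^{2\mu}\sqrt{k+\mu}$. But $\mu^{-1}\log(3\sqrt{k+\mu})$ decreases in $\mu$, and for large $k$ it is at most $2\eta$ at $\mu=k\eta$. This contradicts $\lambda^2=e^{-10\eta}$.

Suppose now that $\mu\le k\eta$, and take $\beta=k(1+\eta)$. Since $\Gamma(k+\mu)/\Gamma(k)\le(k+\mu)^\mu$, the right side of \eqref{eq:contra} is at most $1$. Put $\tau=\lambda\sqrt{\beta/G}$. For large $k$ we have $\E\tau^2=\lambda^2\beta/(k-1)\le e^{-8\eta}$, and so $\E(1-\tau)_+\ge1-e^{-4\eta}\ge\eta$. If $G'$ is Gamma distributed with shape $k-1$, the Chernoff bound gives, for large $k$,
\[
\E[\tau^2;\tau>1]\le\mathbb P\big(G'\le(k-1)e^{-8\eta}\big)\le e^{-(k-1)(1-e^{-8\eta})^2/2}\le k^{-2}.
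\]
By Lemma \ref{lem:q}, the left side of \eqref{eq:contra} is at least $1+D(\eta-9k^{-2})\ge1$. This is again a contradiction.
\end{proof}

\section{Arbitrary radii}\label{sec:radii}

We prove the following statement for a general submodular $F$. It places no bound on the ratio of the largest radius to the smallest.

\begin{thm}\label{thm:sub}
If $|y_i-y_j|\le\frac1{100}|x_i-x_j|$ and $|r_i-r_j|\le\frac1{100}|x_i-x_j|$ for all $i,j$, then $\V(y,r)\le\V(x,r)$.
\end{thm}

Put $\varepsilon=1/25$. After replacing $x$ by $x/4$, we must show that $\V(y,r)\le\V(4x,r)$ under the following assumptions.
\begin{enumerate}
\item $y_i=T(x_i)$, where $T:\R^d\to\R^d$ is smooth and its derivative satisfies $\|T'\|\le\varepsilon$.
\item $|r_i-r_j|\le\varepsilon|x_i-x_j|$ for all $i,j$.
\end{enumerate}
Smoothness costs nothing, since we may mollify the Kirszbraun extension and use the continuity of $\V$.

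\subsection{The deformation}

For a radius $r$ and a scale $\sigma>0$, define
\[
s=\begin{cases}\sigma,&r\le\sigma,\\[2pt] \dfrac{r^2+\sigma^2}{2r},&r\ge\sigma,\end{cases}
\qquad
\gamma=\frac{\partial\log s}{\partial\log\sigma}=\min\Big\{1,\frac{2\sigma^2}{r^2+\sigma^2}\Big\},
\qquad
c=\frac{\sigma^2}{s^3}.
\]
The function $s$ is $C^1$, with $s\ge r/2$ and $0\le\partial\log s/\partial\log r\le1$. Write $s_i,\gamma_i,c_i$ for the values at $r=r_i$. We use the time $t=-\log\sigma$, so that
\begin{equation}\label{eq:dots}
\dot s_i=-\gamma_is_i,\qquad\dot c_i=(3\gamma_i-2)c_i .
\end{equation}
For $(z,w)\in\R^d\times\R^d$ define
\[
a_i=c_i\,(T(z)-y_i),\qquad
u_i=\frac{|z-x_i|^2}{s_i^2}+\frac{s_i^2}{r_i^2}\,|w+a_i|^2 .
\]
The set $\{u_i<1\}$ is a sheared ellipsoid, and its volume is $\omega_{2d}r_i^d$ at all times. The velocity field is
\[
v_i=\big(P_i,\ A_i-c_iT'(z)P_i\big),\qquad
P_i=-\gamma_i(z-x_i),\qquad
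A_i=\gamma_iw+2(1-\gamma_i)a_i .
\]
Its divergence is $-d\gamma_i+d\gamma_i=0$. By \eqref{eq:dots}, along its trajectories
\[
\frac d{dt}(z-x_i)=-\gamma_i(z-x_i),\qquad
\frac d{dt}(w+a_i)=A_i+(3\gamma_i-2)a_i=\gamma_i(w+a_i).
\]
Thus $(z-x_i)/s_i$ and $s_i(w+a_i)$ are conserved, and $\partial_tu_i+\langle v_i,\nabla u_i\rangle=0$. It remains to verify the sign condition of Lemma \ref{lem:flow}.

\begin{lem}\label{lem:sign}
For every $\sigma>0$, we have $Q_{ij}\le0$ wherever $u_i\le1$ and $u_j\le1$.
\end{lem}

\begin{proof}
Put $m_i=(z-x_i)/s_i^2$ and $n_i=(s_i/r_i)^2(w+a_i)$, so that
\[
\tfrac12\nabla u_i=\big(m_i+c_iT'(z)^{\mathsf T}n_i,\ n_i\big).
\]
Write $\Delta g=g_i-g_j$ for any indexed quantity $g$. We have $\Delta(cn)=c_i\Delta n+n_j\Delta c$ and $\Delta(cP)=c_i\Delta P+P_j\Delta c$. On expanding $Q_{ij}$, the two terms $c_i\langle T'\Delta P,\Delta n\rangle$ cancel, leaving
\begin{equation}\label{eq:Q}
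\tfrac12Q_{ij}=\langle\Delta P,\Delta m\rangle+\langle\Delta A,\Delta n\rangle
+\Delta c\,\big(\langle T'\Delta P,n_j\rangle-\langle T'P_j,\Delta n\rangle\big).
\end{equation}
Let $\delta=|x_i-x_j|$ and assume $r_i\ge r_j$. If $r_i\le\sigma$, then $\Delta A=0$ and $\Delta c=0$, and \eqref{eq:Q} equals $-\delta^2/\sigma^2$.

Suppose that $r_i>\sigma$. The quantity $Q_{ij}$ is unchanged by a common rescaling of $z,x,y,r,\sigma$ and the graph of $T$, with $w$ fixed. So we may assume $r_i=1$. Then $s_j\le s_i=(1+\sigma^2)/2\le1$, and
\[
\gamma_i\le\frac{\gamma_i}{s_i^2}=c_i=\frac{8\sigma^2}{(1+\sigma^2)^3}\le2 .
\]
For $l\in\{i,j\}$, the condition $u_l\le1$ gives
\[
|z-x_l|\le1,\qquad|T(z)-y_l|\le\varepsilon,\qquad|w+a_l|\le r_l/s_l\le2 .
\]
In particular $\delta\le2$, and so $1-r_j\le\varepsilon\delta\le0.08$. Each $g\in\{\gamma,\,c,\,s^{-2},\,(s/r)^2\}$ has the property that $\log g$ is $3$-Lipschitz in $\log r$. Hence, for each of them,
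\begin{equation}\label{eq:lip}
|\Delta g|\le(r_j^{-3}-1)\,g_i\le4\varepsilon\delta\,g_i .
\end{equation}

We now bound the three terms of \eqref{eq:Q}. For the first,
\[
\Delta P=\gamma_i(x_i-x_j)-(z-x_j)\Delta\gamma,\qquad
\Delta m=-s_i^{-2}(x_i-x_j)+(z-x_j)\Delta(s^{-2}).
\]
By \eqref{eq:lip} and the identity $\gamma_is_i^{-2}=c_i$,
\[
\langle\Delta P,\Delta m\rangle\le-c_i\delta^2(1-8\varepsilon-16\varepsilon^2).
\]

For the second term, note that $|a_i|\le2\varepsilon$, so $|w-2a_i|\le2+6\varepsilon\le3$. Therefore
\begin{align*}
|\Delta a|&=|c_i(y_j-y_i)+(T(z)-y_j)\Delta c|\le2c_i\varepsilon\delta,\\
|\Delta A|&=|(w-2a_i)\Delta\gamma+2(1-\gamma_j)\Delta a|\le16c_i\varepsilon\delta,\\
|\Delta n|&=|s_i^2\Delta a+(w+a_j)\Delta(s^2/r^2)|\le12\varepsilon\delta .
\end{align*}
So the second term is at most $192c_i\varepsilon^2\delta^2$.

For the third term, we have $|\Delta P|\le2\delta$, $|n_j|\le s_j/r_j\le2$, $|P_j|\le1$ and $|\Delta n|\le\delta$. So it is at most $4\varepsilon\delta c_i\cdot5\varepsilon\delta=20c_i\varepsilon^2\delta^2$. Altogether,
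\[
\tfrac12Q_{ij}\le-c_i\delta^2(1-8\varepsilon-228\varepsilon^2),
\]
and the bracket equals $197/625>0$.
\end{proof}

\subsection{The endpoints}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
By Lemmas \ref{lem:flow} and \ref{lem:sign}, the integral $\int F(\{i:u_i<1\})\,dz\,dw$ does not decrease as $\sigma$ decreases. We compute its two limits by dominated convergence. Let $\rho=\sqrt{1-|U|^2}$, with $U$ uniform on the unit ball of $\R^d$.

For $\sigma\ge\max_ir_i$, substitute $z'=z/\sigma$ and $w'=\sigma w+T(z)$. This map has Jacobian $1$ and gives
\[
u_i=|z'-x_i/\sigma|^2+|w'-y_i|^2/r_i^2 .
\]
Letting $\sigma\to\infty$ and integrating first in $w'$, we obtain the limit $\omega_d\,\E\,\V(y,\rho r)$.

As $\sigma\to0$ we have $s_i\to r_i/2$ and $c_i\to0$. The substitution $z'=2z$, $w'=w/2$ also has Jacobian $1$, and
\[
u_i\to|z'-2x_i|^2/r_i^2+|w'|^2 .
\]
So this limit is $\omega_d\,\E\,\V(2x,\rho r)$.

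Finally, $b=\E\rho^d=\omega_{2d}/\omega_d^2=\binom d{d/2}^{-1}\ge2^{-d}$. Lemma \ref{lem:avg} now gives
\[
b\,\V(y,r)\le\E\,\V(y,\rho r)\le\E\,\V(2x,\rho r)\le b\,\V(2b^{-1/d}x,r)\le b\,\V(4x,r). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
Suppose that $B(y_j,r_j)\subseteq B(y_i,r_i)$ for some $i\ne j$. For \eqref{eq:union}, delete the index $j$. This preserves the left side and does not increase the right side. For \eqref{eq:inter}, delete the index $i$. This preserves the left side and does not decrease the right side. After finitely many deletions no such inclusion remains, and therefore
\[
|r_i-r_j|\le|y_i-y_j|\le\tfrac1{100}|x_i-x_j|
\]
for all remaining indices. Theorem \ref{thm:sub} applies.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Entropy of mixtures}

We pass from volumes to entropies through the standard coverage formula for a Poisson process of balls. It is essential that \eqref{eq:union} carries no multiplicative loss, since any such loss would make the comparison through \eqref{eq:xlogx} diverge at $s=0$.

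\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let $\nu$ be the measure on $\R^d\times(0,\infty)$ with density $1/(\omega_dr^d)$ with respect to the law of $(X,R)$. The densities of $X+W$ and $T(X)+W$ are
\[
f(z)=\nu\{(x,r):z\in B(x,r)\},\qquad g(z)=\nu\{(x,r):z\in B(T(x),r)\}.
\]
Let $\{(x_i,r_i)\}$ be a Poisson process with intensity $s\nu$. A point $z$ lies in $\bigcup_iB(x_i,r_i)$ with probability $1-e^{-sf(z)}$, and in $\bigcup_iB(T(x_i),r_i)$ with probability $1-e^{-sg(z)}$. By monotone convergence, \eqref{eq:union} holds for countable families. Taking expectations gives
\begin{equation}\label{eq:poisson}
\int(1-e^{-sg})\le\int(1-e^{-sf})\qquad\text{for all }s>0 .
\end{equation}

For $a\ge0$ we have
\begin{equation}\label{eq:xlogx}
-a\log a=\int_0^\infty\big(1-e^{-sa}-a(1-e^{-s})\big)\frac{ds}{s^2},
\end{equation}
because both sides vanish at $a=0$ and $a=1$ and have second derivative $-1/a$. The integrand is non-negative for $a\le1$ and non-positive for $a\ge1$. So Tonelli's theorem applies to the positive and negative parts separately. Whenever $h(f)$ is defined, it follows that
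\[
h(f)=\int_0^\infty\Big(\int(1-e^{-sf})\,dz-(1-e^{-s})\Big)\frac{ds}{s^2},
\]
and likewise for $g$. Thus \eqref{eq:poisson} gives $h(g)\le h(f)$.

Up to a positive constant, $a^\alpha$ equals $\int_0^\infty(1-e^{-sa})s^{-1-\alpha}ds$ for $0<\alpha<1$, and $\int_0^\infty(e^{-sa}-1+sa)s^{-1-\alpha}ds$ for $1<\alpha<2$. These orders therefore follow from \eqref{eq:poisson} and $\int f=\int g$. Letting $s\to\infty$ in \eqref{eq:poisson} gives $\alpha=0$. For an integer $\alpha\ge2$,
\[
\int f^\alpha=\int\Big|\bigcap_{i=1}^\alpha B(x_i,r_i)\Big|\,d\nu^{\otimes\alpha},
\]
so \eqref{eq:inter} gives $\int f^\alpha\le\int g^\alpha$. The order $\infty$ follows by taking the limit.
\end{proof}

\subsection{Hypothesis testing}

Suppose that hypothesis $i\in\{1,\dots,N\}$ has prior probability $p_i$ and produces an observation with density $\psi_i(|z-x_i|)$, where $\psi_i$ is non-increasing. Let $P_e(x)$ be the smallest achievable probability of error.

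\begin{coro}
If $y$ is a $\frac1{100}$-contraction of $x$, then $P_e(y)\ge P_e(x)$.
\end{coro}

\begin{proof}
The Bayes rule has success probability
\[
\int\max_ip_i\psi_i(|z-x_i|)\,dz=\int_0^\infty\Big|\bigcup_i\{z:p_i\psi_i(|z-x_i|)>t\}\Big|\,dt .
\]
Up to null sets, each set in the union is empty or is a ball about $x_i$ whose radius does not depend on the configuration. Apply \eqref{eq:union} for each $t$.
\end{proof}

\subsection{Channel capacity}

Let $W$ have a spherically symmetric, radially non-increasing density with finite entropy. Let $X$ be independent of $W$, with $\mathbb P(X=x_i)=p_i$, and put $I_p(x)=I(X;X+W)=h(X+W)-h(W)$. This is the concavity deficit of the output mixture. Up to an absolute dilation, it is determined by the pairwise distances in the constellation.

\begin{coro}
If $a|x_i-x_j|\le|y_i-y_j|\le A|x_i-x_j|$ for all $i,j$, then
\[
I_p(ax/100)\le I_p(y)\le I_p(100Ax).
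\]
The same inequalities hold for the capacity $\max_pI_p$.
\end{coro}

\begin{proof}
Apply Kirszbraun's theorem and Theorem \ref{thm:entropy} twice, and then maximize over $p$.
\end{proof}

\section{Conclusions}

The Kneser--Poulsen inequalities for unions and intersections, and the corresponding monotonicity of the entropy of mixtures, hold in every dimension for contractions whose Lipschitz constant is at most an absolute constant. For congruent balls the constant is at least $1/2$, and it tends to $1$ for intersections and for subexponential families. Whether it equals $1$ remains open for $d\ge3$. For general unimodal components, the non-integer R\'enyi orders above $2$ are also not covered by our argument.

\end{document}
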